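\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\vs}{\vskip.075in}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\trace}{trace}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Random growth models with detailed balance]{Edwards--Wilkinson limits of random growth models with detailed balance}
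\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, the stationary growth of a random surface driven by a local rule with detailed balance has a Gaussian limit under parabolic scaling. No convexity, smallness, mixing or gradient condition is needed. For Glauber dynamics of gradient Gibbs measures with a convex potential, with real or integer heights, the limit is the Edwards--Wilkinson equation. Its noise coefficient is positive for real heights and for square ice. Its diffusion matrix is positive definite for the potentials $|s|^\alpha$, $\alpha>1$, at every slope, and for square ice at zero slope. The proofs combine a long wave expansion that needs no spectral gap with a Perron--Frobenius argument based on monotonicity.
\end{abstract}

\maketitle

\section{Introduction}

This paper finds the parabolic scaling limit of stationary random growth models that satisfy detailed balance, in every dimension and at fixed noise strength. The limit is always Gaussian. For Glauber dynamics of gradient Gibbs measures with a convex potential it is the Edwards--Wilkinson equation \cite{EW}
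\begin{equation}\label{ew}
u_t=\trace(\Theta D^2u)+\sqrt{2\mu}\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise, $\mu\ge 0$ is the mobility and $\Theta$ is a nonnegative symmetric matrix.

\vs
The starting point is the work of Chatterjee and Souganidis \cite{CS}, which, following \cite{C}, determined the scaling limits of deterministic growth rules that are monotone and commute with the addition of constants. Its main examples are Glauber dynamics from which the randomness has been removed, by setting the temperature to zero and replacing a random minimizer with a midpoint. The question behind both papers is what happens in dimension $d>1$ when the noise is kept. The expected answer has two halves. A surface whose speed depends nonlinearly on its slope should be governed by the Kardar--Parisi--Zhang equation \cite{KPZ}. A surface that obeys detailed balance should be governed by \eqref{ew}; see Spohn \cite{Sp}. We treat the second half.

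\vs
Here is a typical result. Let $V(s)=s^4$. At rate one, replace the height $h(x)$ at each $x\in\Z^d$ by a sample from the density proportional to
\[
s\mapsto\exp\Big(-\sum_{i=1}^d\big[V(s-h(x+e_i))+V(s-h(x-e_i))\big]\Big).
\]
The rule studied in \cite{CS} takes the mode of this density instead. Start from the ergodic Gibbs measure of any slope. Then the field
\[
\ep^{1-d/2}\big(h(x/\ep,t/\ep^2)-h(x/\ep,0)\big)
\]
converges to the increment $u(x,t)-u(x,0)$ of the stationary solution of \eqref{ew}, with $\mu>0$ and $\Theta$ positive definite.

\vs
In general we prove the following.
\begin{enumerate}
\item For every finite range rule that is reversible for an ergodic measure with square integrable gradients, the limit exists and is Gaussian (Theorem~\ref{general}).
\item For real heights and the heat-bath rule, $\mu>0$ for every potential with square integrable force, convex or not. If the potential is convex, the limit is \eqref{ew}. For a class containing $|s|^\alpha$ for all $\alpha>1$, $\Theta$ is positive definite (Theorem~\ref{real}).
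\item For integer heights and monotone rules such as Metropolis, the limit is \eqref{ew} for every convex potential, hard constraints included, and every slope that is not extremal (Theorem~\ref{integer}). For square ice, that is, the Glauber dynamics of $3$-colorings of $\Z^2$, $\mu>0$ at all these slopes and $\Theta$ is positive definite at zero slope (Theorem~\ref{ice}).
\end{enumerate}

\vs
Earlier dynamical limits for $d\geq2$ rest on the gradient condition, which says that the drift of the height is a discrete divergence. It holds for Langevin dynamics. There, for uniformly convex $V$, Funaki and Spohn \cite{FS} proved the hydrodynamic limit, and Giacomin, Olla and Spohn \cite{GOS}, building on Naddaf and Spencer \cite{NS}, obtained \eqref{ew}. The convexity assumption was relaxed in \cite{AnT,D}. The gradient condition also holds for a dynamics of lozenge tilings with long jumps \cite{LT}. It fails for Glauber dynamics, apart from special cases such as the heat-bath rule with quadratic $V$; see the survey \cite{T}. For single flips of tilings, the literature gives bounds on time scales \cite{CMST,AT}. Static Gaussian limits are known for particular models, for instance in \cite{BSp,AW,DKLM}. To our knowledge, none of the three statements above was known for $d\ge2$.

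\vs
The usual way to do without the gradient condition is Varadhan's method \cite{Va,Lu}. It requires a sharp spectral gap estimate (see \cite{BaS}), which is not available here. We work instead with an operator $\Delta$ that governs the response of the surface to local changes. It is a version for jump processes of the operator of Helffer and Sj\"ostrand \cite{HS}, and its nonnegativity is a Bochner type inequality as in \cite{BCDP}. We expand $\Delta$ at small wave numbers, as in the Bloch wave approach to homogenization \cite{CV,BiS}. The key observation is that nonnegativity at \emph{all} wave numbers already implies an estimate of Kipnis--Varadhan type \cite{KV}, and that this estimate can replace the gap. Monotonicity, the structural assumption of \cite{CS}, is used to show that there is only one slow mode. The argument for square ice uses the tower moves of Luby, Randall and Sinclair \cite{LRS}.

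\vs
The results have limits. They concern the growth of stationary surfaces, and not the law of the surface at a single time or its evolution far from equilibrium. We prove that $\mu$ and $\Theta$ are nondegenerate only in the cases listed. Some restriction is necessary, since $\mu=0$ for a flat phase with summable height correlations. For real heights with hard constraints, we obtain only the first statement.

\vs
Section~\ref{setup} describes the models and the scaling. Section~\ref{linear} contains the general convergence theorem. Real and integer heights are treated in Sections~\ref{realsec} and \ref{intsec}.

\section{The general setup}\label{setup}

A surface is a function $h:\Z^d\to\R$, and $\Omega$ is the set of surfaces modulo additive constants. We write $(\tau_xh)(y)=h(x+y)$ and $\tau_xF=F\circ\tau_x$, and $\delta_x$ is the indicator function of $x$. Fix $R\ge1$ and let
\[
A=\{a\in\Z^d:|a|_1\le R\},\qquad B=A\setminus\{0\}.
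\]

A growth rule is a probability kernel $\pi(h,d\sigma)$ from $\Omega$ to $\R$ that depends only on the differences $h(a)-h(0)$, $a\in B$. Every site has a Poisson clock of rate one. When the clock at $x$ rings, $h$ becomes $h+\sigma\delta_x$, where $\sigma$ has law $\pi(\tau_xh,\cdot)$. The generator is
\[
L=\sum_x(\Pi_x-1),\qquad \Pi_xF(h)=\int F(h+\sigma\delta_x)\,\pi(\tau_xh,d\sigma).
\]
We fix a probability measure $\nu$ on $\Omega$, with expectation $\E$, and assume throughout that
\begin{equation}\label{ass}
\begin{cases}
\nu\text{ is invariant and ergodic under translations,}\\
\E(h(a)-h(0))^2<\infty\text{ for }a\in B,\text{ and}\\
\Pi_0\text{ is self-adjoint on }L^2(\nu).
\end{cases}
\end{equation}
The last condition is detailed balance.

\vs
Let $P_t=e^{tL}$, and let $L^\Lambda$ and $P^\Lambda_t$ be the corresponding objects when only the clocks in a finite set $\Lambda$ ring. A function is local if it depends on finitely many height differences. The usual graphical construction \cite{Li} shows that the influence of a site on $P_t^\Lambda F$, for $F$ bounded and local, decays superexponentially with its distance from the support of $F$. It follows that $P^\Lambda_t\to P_t$ strongly in $L^2(\nu)$ as $\Lambda\uparrow\Z^d$, and that the bounded local functions are a core for $L$.

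\vs
Let $(h_t)_{t\in\R}$ be the stationary process with marginal $\nu$. The growth $Z(x,t)$ is the sum of the jumps at $x$ during $(0,t]$. For $J\in C_c^\infty(\R^d)$, its parabolic scaling is
\[
Z^\ep(J,t)=\ep^{1+d/2}\sum_xJ(\ep x)\,Z(x,t/\ep^2).
\]
We say that $Z^\ep$ has a \emph{Gaussian limit with symbol} $\rho(\xi,s)$ if, for every finite family of test functions, the processes $Z^\ep(J,\cdot)$ converge jointly in law, locally uniformly in time, to a centered Gaussian process $\mathcal Z$ with
\begin{equation}\label{cov}
\begin{split}
\E\,\mathcal Z(J,t)\mathcal Z(J',t')&=\tfrac12\big(C_t+C_{t'}-C_{|t-t'|}\big)(J,J'),\\
C_t(J,J')&=2\int_0^t\!\int_{\R^d}\hat J(\xi)\overline{\hat J'(\xi)}\,\rho(\xi,s)\,\frac{d\xi}{(2\pi)^d}\,ds.
\end{split}
\end{equation}
When $\rho(\xi,s)=\mu e^{-s\,\xi\cdot\Theta\xi}$, this is the law of $u(\cdot,t)-u(\cdot,0)$ for the solution of \eqref{ew} on which the noise has acted since time $-\infty$. We then say that $Z^\ep$ \emph{converges to} \eqref{ew}.

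\vs
In the examples $R=1$, and $\nu$ is a gradient Gibbs measure for a symmetric potential $V$, into which the temperature is absorbed. This means that, given the heights outside a finite set, the heights inside have density proportional to $e^{-H}$, where $H$ is the sum of $V(h(x)-h(y))$ over the edges that touch the set. The slope $p$ of $\nu$ is defined by $\E(h(a)-h(0))=p\cdot a$. For convex $V$, ergodic measures of all slopes that are not extremal are constructed in \cite{Sh}.

\section{The linearized dynamics}\label{linear}

This section uses only \eqref{ass}. Hilbert spaces are complexified when Fourier transforms appear.

\subsection{Forms}
For $F\in L^2(\nu)$ let $\nabla_xF(h,\sigma)=F(h+\sigma\delta_x)-F(h)$, and let $\cH_x$ be the closure of the range of $\nabla_x$ in $L^2(\frac12\nu(dh)\pi(\tau_xh,d\sigma))$. Detailed balance gives $\nabla_x^*\nabla_x=1-\Pi_x$. We call the elements $g=(g_x)$ of $\cH=\bigoplus_x\cH_x$ forms. We write $\nabla F=(\nabla_xF)_x$ for $F$ in the form domain of $L$, and $\nabla^*g=\sum_x\nabla_x^*g_x$ for finitely supported $g$.

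\vs
Say that $y$ is far from $x$ if $y\notin x+A$. In that case $\Pi_y$, acting on the variable $h$, is a self-adjoint contraction of $\cH_x$, and it commutes with $\nabla_x$ and $\Pi_x$. Let $K_x$ be the self-adjoint operator on $\cH_x$ associated with the closed form $\sum_{y\text{ far from }x}\la g_x,(1-\Pi_y)g_x\ra$, and define
\begin{equation}\label{delta}
(\Delta g)_x=K_xg_x+\sum_{y\in x+A}\nabla_x\nabla_y^*g_y.
\end{equation}
The second term is bounded and symmetric, so $\Delta$ is self-adjoint on $\cH$.

\begin{lemma}\label{inter}
We have $\Delta\ge0$. For $F$ in the form domain of $L$ and $\lambda,t>0$,
\[
\nabla(\lambda-L)^{-1}F=(\lambda+\Delta)^{-1}\nabla F\quad\text{and}\quad\nabla P_tF=e^{-t\Delta}\nabla F.
\]
\end{lemma}

\begin{proof}
Let $x$ and $y$ be far, and put $\kappa_{xy}=\la g_x,(1-\Pi_y)g_x\ra$. Then
\[
|\la\nabla_x^*g_x,\nabla_y^*g_y\ra|\le(\kappa_{xy}\kappa_{yx})^{1/2}\le\tfrac12(\kappa_{xy}+\kappa_{yx}).
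\]
Indeed, for $g_x=\nabla_xF$ and $g_y=\nabla_yG$ this is the Cauchy--Schwarz inequality for the nonnegative operator $(1-\Pi_x)(1-\Pi_y)$, and the general case follows by density. Summing over far pairs gives
\begin{equation}\label{bochner}
\|\nabla^*g\|^2\le\la g,\Delta g\ra
\end{equation}
for finitely supported $g$ in the form domain of $\Delta$. By truncation, $\Delta\geq0$ and $\nabla^*$ extends continuously to the whole form domain.

If $F$ is bounded and local, then $K_x\nabla_xF=\nabla_x\sum_{y\text{ far}}(1-\Pi_y)F$, so $\Delta\nabla F=-\nabla LF$. Fix $g\in\cH$ and let $u=(\lambda+\Delta)^{-1}g$. For $G=(\lambda-L)F$ we get
\[
\la g,\nabla(\lambda-L)^{-1}G\ra=\la u,\nabla G\ra=\la\nabla^*u,G\ra.
\]
Such $G$ are dense in $L^2(\nu)$, and the two outer terms are continuous in $G\in L^2(\nu)$. Hence they agree for all $G$. For $G$ in the form domain, the last term again equals the middle one. This is the first identity, and the second follows by iterating it.
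\end{proof}

We identify $\cH$ with $\ell^2(\Z^d;\cH_0)$ by writing $g_x=\tau_xg(x)$, and we set $\hat g(k)=\sum_xe^{-ik\cdot x}g(x)$. Then $\widehat{\Delta g}(k)=\Delta_k\hat g(k)$, where
\[
\Delta_k=K_0+\sum_{a\in A}e^{ik\cdot a}\sB_a,\qquad\sB_a=\nabla_0\tau_a\nabla_0^*.
\]
The $\sB_a$ are bounded. By Lemma~\ref{inter}, $\Delta_k\ge0$ for almost every $k$, and hence, by continuity, for every $k$.

\vs
The height itself corresponds to the element $\eta(h,\sigma)=\sigma$ of $\cH_0$. More precisely, if $j:\Z^d\to\R$ has finite support and sum zero, then $X_j=\sum_xj(x)h(x)$ is a local function in $L^2(\nu)$, and $\nabla X_j$ is the form $j\eta=(j(x)\eta)_x$. Note that $K_0\eta=0$.

\subsection{Long waves}
Let $\cN$ be the kernel of $\Delta_0$ and $\cP$ the orthogonal projection onto $\cN$. We define
\[
\eta_*=\cP\eta\quad\text{and}\quad\mu=\|\eta_*\|^2.
\]
Nothing is assumed about the spectrum of $\Delta_0$ near $0$.

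\begin{lemma}\label{bloch}
There are bounded operators $\cD(\xi)\ge0$ on $\cN$, quadratic in $\xi\in\R^d$, such that, for all $\xi$ and all $\lambda,t>0$, as $\ep\to0$ and strongly in $\cH_0$,
\[
(\lambda+\ep^{-2}\Delta_{\ep\xi})^{-1}\to(\lambda+\cD(\xi))^{-1}\cP\quad\text{and}\quad e^{-t\ep^{-2}\Delta_{\ep\xi}}\to e^{-t\cD(\xi)}\cP.
\]
\end{lemma}

\begin{proof}
Fix $\xi$, and let $Q_\ep$ be the quadratic form of $\Delta_{\ep\xi}$. Write
\[
\Delta_{\ep\xi}=\Delta_0+\ep\sB'+\ep^2\sB''_\ep,
\]
where $\sB'=i\sum_a(\xi\cdot a)\sB_a$ and $\sB''_\ep\to\sB''=-\frac12\sum_a(\xi\cdot a)^2\sB_a$ in norm. For $v\in\cN$ and $w$ in the form domain,
\[
0\le Q_\ep(v+\ep w)=\ep\la v,\sB'v\ra+\ep^2\big(Q_0(w)+2\operatorname{Re}\la\sB'v,w\ra+\la v,\sB''v\ra\big)+O(\ep^3).
\]
This holds for both signs of $\ep$. Hence $\la v,\sB'v\ra=0$, and, after optimizing over multiples of $w$,
\[
|\la\sB'v,w\ra|^2\le\la v,\sB''v\ra\,Q_0(w).
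\]
The closure of the range of $\Delta_0^{1/2}$ is $\cN^\perp$. So there is a unique $Sv\in\cN^\perp$ with
\begin{equation}\label{S}
\la\sB'v,w\ra=\la Sv,\Delta_0^{1/2}w\ra\quad\text{for all }w,
\end{equation}
and $\|Sv\|^2\le\la v,\sB''v\ra$. The operator $S$ is linear in $\xi$. We set $\cD(\xi)=\cP\sB''\cP-S^*S\ge0$.

Let $u_\ep=(\lambda+\ep^{-2}\Delta_{\ep\xi})^{-1}f$. Then $\|u_\ep\|=O(1)$ and $Q_\ep(u_\ep)=O(\ep^2)$. We use nonnegativity a second time, at the wave number $2\ep\xi$:
\[
Q_0(u_\ep)=2Q_\ep(u_\ep)-Q_{2\ep}(u_\ep)+O(\ep^2)\le O(\ep^2).
\]
Thus $z_\ep=\ep^{-1}\Delta_0^{1/2}u_\ep$ is bounded. Along a subsequence, $u_\ep\rightharpoonup u\in\cN$ and $z_\ep\rightharpoonup z\in\cN^\perp$. The equation for $u_\ep$ is
\[
\lambda\la u_\ep,w\ra+\ep^{-1}\la z_\ep,\Delta_0^{1/2}w\ra+\ep^{-1}\la u_\ep,\sB'w\ra+\la u_\ep,\sB''_\ep w\ra=\la f,w\ra.
\]
Multiplying by $\ep$ and using \eqref{S}, we find $z=-Su$. Next take $w=v\in\cN$. The second term vanishes, and the third equals $\la z_\ep,Sv\ra$ by \eqref{S}. In the limit, $(\lambda+\cD(\xi))u=\cP f$.

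The resolvents therefore converge weakly for every $\lambda>0$. The function $\lambda\mapsto\la f,u_\ep\ra$ is convex with derivative $-\|u_\ep\|^2$, so the norms converge too, and the convergence is strong. For the semigroups, apply to the resolvents with $\lambda=1$ the function $r\mapsto e^{-t(1/r-1)}$, which is continuous on $[0,1]$ and vanishes at $0$.
\end{proof}

\subsection{Convergence of the growth}
The general result is the following.

\begin{theorem}\label{general}
Assume \eqref{ass}. Then $Z^\ep$ has a Gaussian limit with symbol
\[
\rho(\xi,s)=\la\eta_*,e^{-s\cD(\xi)}\eta_*\ra.
\]
If the vectors $v(\xi)=(1+\cD(\xi))^{-1}\eta_*$, $\xi\in\R^d$, span a space of dimension at most one, then $Z^\ep$ converges to \eqref{ew} with $\mu=\|\eta_*\|^2$.
\end{theorem}

\begin{proof}
We begin with three identities. Let $\tilde N_x(ds,d\sigma)$ be the compensated point process of the jumps at $x$. For a square integrable map $s\mapsto g_s\in\cH$, set
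\[
I(g)=\sum_x\iint(g_s)_x(h_{s-},\sigma)\,\tilde N_x(ds,d\sigma),\qquad\text{so that}\quad\E I(g)^2=2\int\|g_s\|^2ds.
\]
For finitely supported $j$, let $Z(j,t)=\sum_xj(x)Z(x,t)$. The first identity is
\begin{equation}\label{semimart}
Z(j,t)=I(\one_{(0,t]}\,j\eta)-\int_0^t\nabla^*(j\eta)(h_s)\,ds.
\end{equation}
With \eqref{bochner}, it shows that $j\mapsto Z(j,t)$ is continuous from $\ell^2$ to $L^2$. Functions of sum zero are dense in $\ell^2$, so we may assume that $Z(j,t)=X_j(h_t)-X_j(h_0)$ when proving the other two.

By reversibility and Lemma~\ref{inter},
\begin{equation}\label{var}
\E Z(j,t)Z(j',t)=2\la X_j,(1-P_t)X_{j'}\ra=2\int_0^t\la j\eta,e^{-s\Delta}j'\eta\ra\,ds,
\end{equation}
and the covariances at different times follow from this by the rule in the first line of \eqref{cov}. Next, Dynkin's formula, extended from the core, gives for $T>0$
\[
X_j(h_t)=P_{t+T}X_j(h_{-T})+I\big(\one_{(-T,t]}(s)\nabla P_{t-s}X_j\big).
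\]
Subtracting the same formula with $t=0$ yields
\begin{equation}\label{rep}
Z(j,t)=I(g)+\mathcal R,\qquad g_s=\big(\one_{(-T,t]}(s)e^{-(t-s)\Delta}-\one_{(-T,0]}(s)e^{s\Delta}\big)j\eta.
\end{equation}
By the spectral theorem,
\[
\E\mathcal R^2=\|(P_{t+T}-P_T)X_j\|^2\le t^2T^{-1}\|j\eta\|^2.
\]

We now rescale, taking $j=\ep^{1+d/2}J(\ep\,\cdot)$ and replacing $t,T$ by $t/\ep^2,T/\ep^2$. Then $\E\mathcal R^2=O(t^2/T)$ uniformly in $\ep$. Define $\Phi_s:\R^d\to\cH_0$ by $\hat\Phi_s(\xi)=\hat J(\xi)e^{-s\cD(\xi)}\eta_*$. This is a Schwartz function, with bounds that are locally uniform in $s\geq0$. Poisson summation, Plancherel's theorem, Lemma~\ref{bloch} and dominated convergence give, for $s>0$,
\begin{equation}\label{twoscale}
\ep^d\sum_x\Big\|\big(e^{-s\ep^{-2}\Delta}J(\ep\,\cdot)\eta\big)(x)-\Phi_s(\ep x)\Big\|^2\to0.
\end{equation}
In view of \eqref{var}, the covariances of $Z^\ep$ converge to \eqref{cov}.

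Let $Y^\ep$ be a finite linear combination of variables $Z^\ep(J,t)$. By \eqref{rep} and \eqref{twoscale}, up to an error that is arbitrarily small in $L^2$ as $\ep\to0$, we have $Y^\ep=I(g^\ep)$ with
\[
g^\ep_s(x)=\ep^{1+d/2}\Psi(\ep^2s,\ep x).
\]
At the cost of another such error, we may take $\Psi=\sum_l\phi_lf_l$, a finite sum in which the $\phi_l$ are continuous with compact support and the $f_l(h,\sigma)$ are bounded. The martingale defined by $I(g^\ep)$ then has jumps of size $O(\ep^{1+d/2})$, and its predictable bracket at the final time is
\[
\int\ep^d\sum_x\int\Psi(s,\ep x)(\tau_xh_{s/\ep^2},\sigma)^2\,\pi(\tau_xh_{s/\ep^2},d\sigma)\,ds.
\]
For each $s$ the surface $h_{s/\ep^2}$ has law $\nu$. By the spatial ergodic theorem, the bracket converges in $L^1$ to a constant. The martingale central limit theorem \cite[Chapter VIII]{JS} now shows that $I(g^\ep)$, and hence $Y^\ep$, is asymptotically Gaussian.

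For tightness, subtract from \eqref{semimart} the same identity for the time reversed process. The drifts cancel, so $Z^\ep(J,\cdot)$ is half the difference of a forward and a backward martingale. By the argument just given and Doob's inequality, each of these converges to a Brownian motion, locally uniformly in time.

Finally, $v(0)=\eta_*$. If all the $v(\xi)$ lie on one line and $\mu>0$, then $\eta_*$ is an eigenvector of every $\cD(\xi)$. Its eigenvalue is a nonnegative quadratic form $\xi\cdot\Theta\xi$. If $\mu=0$, the limit vanishes and we take $\Theta=0$.
\end{proof}

By \eqref{var}, $\mu$ is the usual Green--Kubo mobility, $\mu=\lim_{t\to\infty}(2t)^{-1}\sum_x\E Z(0,t)Z(x,t)$. The next lemma bounds it from below.

\begin{lemma}\label{flow}
Let $\beta\in\cH_0$ be real and nonzero, and let $G=\nabla_0^*\beta$. Fix a nonzero $\phi\in C_c^\infty(\R^d)$, and let $j_n$ be $\phi(\cdot/n)$ normalized in $\ell^2(\Z^d)$. If $\sum_xj_n(x)\tau_xG\to0$ in $L^2(\nu)$, then $\mu\ge\la\beta,\eta\ra^2/\|\beta\|^2$.
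\end{lemma}

\begin{proof}
If $j$ has finite support and sum zero, Lemma~\ref{inter} gives
\[
|\la j_n\beta,(1-e^{-t\Delta})j\eta\ra|=|\la\nabla^*(j_n\beta),X_j-P_tX_j\ra|\le\sqrt t\,\|\nabla^*(j_n\beta)\|\,\|j\eta\|.
\]
By density, the inequality between the outer terms also holds for $j=j_n$. The right side then tends to $0$. The left side tends to $|\la\beta,(1-e^{-t\Delta_0})\eta\ra|$, since $|\hat j_n|^2$ concentrates at $k=0$. Letting $t\to\infty$, we get $\la\beta,\eta\ra=\la\beta,\eta_*\ra$, and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Real heights}\label{realsec}

In this section $R=1$, the potential $V:\R\to\R$ is symmetric and locally Lipschitz, and $\nu$ is a gradient Gibbs measure for $V$. The rule is the heat-bath rule. Thus $\Pi_x=E_x$, the conditional expectation given all heights except $h(x)$. We write $\Cov_x$ and $\Var_x$ for the corresponding covariance and variance, and $\partial_x$ for the derivative with respect to $h(x)$. Besides \eqref{ass}, we assume that
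\begin{equation}\label{force}
\E V'(h(a)-h(0))^2<\infty\quad\text{for }a\in B.
\end{equation}
The map $\nabla_0^*$ identifies $\cH_0$ isometrically with $\{G\in L^2(\nu):E_0G=0\}$.

\begin{theorem}\label{real}
Assume \eqref{ass} and \eqref{force}.
\begin{enumerate}
\item[(i)] The mobility satisfies $\mu\ge1/\E\big(\sum_{a\in B}V'(h(0)-h(a))\big)^2>0$.
\item[(ii)] If $V$ is convex, then $Z^\ep$ converges to \eqref{ew}.
\item[(iii)] Suppose in addition that the gradients of $h$ have moments of all orders and that, for some $c,C,\ell>0$,
\begin{equation}\label{poly}
|V'(s)|\le C(1+|s|)^\ell\quad\text{and}\quad V''(s)\ge\gamma(s):=c\min(|s|,|s|^{-1})^\ell.
\end{equation}
Then $\Theta$ is positive definite.
\end{enumerate}
\end{theorem}

For convex $V$, the ergodic measure of a given slope in \cite[Chapter 8]{Sh} is a limit of tilted measures on tori. It is therefore log-concave, and its gradients have moments of all orders. So (i) and (ii) apply, at every slope and temperature, to every convex $V$ of polynomial growth. This includes the solid-on-solid potential $|s|$ and potentials with a flat bottom. Part (iii) applies to $|s|^\alpha$ for all $\alpha>1$.

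\subsection{The mobility}
We prove (i). Let $G=\sum_{a\in B}V'(h(0)-h(a))$. Integration by parts in $h(0)$ gives $E_0G=0$ and $\E[G\,(h(0)-h(e_1))]=1$. So $G$ defines an element $\beta\in\cH_0$ with $\|\beta\|^2=\E G^2$ and $\la\beta,\eta\ra=1$.

Let $b(x)=\E[G\,\tau_xG]$. Only the terms of $\tau_xG$ that involve $h(0)$ contribute. Hence $b$ vanishes outside $A$, and $b(a)=\E[G\,V'(h(a)-h(0))]$ for $a\in B$. Since $V'$ is odd, $\sum_xb(x)=0$. Therefore
\[
\Big\|\sum_xj_n(x)\tau_xG\Big\|^2=-\frac12\sum_{a\in B}b(a)\,\|j_n(\cdot+a)-j_n\|^2\to0,
\]
and Lemma~\ref{flow} applies. \qed

\subsection{Convex potentials}
We prove (ii). The plan is to show that the derivatives $\partial_0v(\xi)$ are invariant densities of one ergodic Markov operator.

\vs
We regard $\partial_0$ as an operator from $\cH_0$ to $L^1(\nu)$, defined on the functions that are locally absolutely continuous in $h(0)$ and have an integrable derivative. It is injective. It is also closed, since the conditional densities are continuous and positive. For $a\in B$ define
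\[
\Gamma_aG=\Cov_a\big(\tau_aG,V'(h(a)-h(0))\big).
\]
By \eqref{force}, $\Gamma_a$ is bounded from $\cH_0$ to $L^1(\nu)$. Let $K'=\sum_{y\ne0}(1-E_y)$, defined through its quadratic form on $L^2(\nu)$. Its resolvents extend to positive operators on $L^1(\nu)$, and $(1+K')^{-1}$ preserves integrals.

\begin{lemma}\label{deriv}
For every $\xi$, the vector $v=v(\xi)$ is in the domain of $\partial_0$, and
\[
\partial_0v=(1+K')^{-1}\sum_{a\in B}\Gamma_av.
\]
\end{lemma}

\begin{proof}
Let $j=\delta_0-\delta_{e_1}$ and $U^\Lambda=\lambda(\lambda-L^\Lambda)^{-1}X_j$. Because $V$ is convex, each quantile of the conditional law of $h(y)$ is a nondecreasing function of the neighboring heights. It also commutes with the addition of constants, so it is $1$-Lipschitz in the supremum norm \cite{CT}. Hence $U^\Lambda$ is a Lipschitz function of finitely many heights.

For such a function $F$ we have $\partial_xE_xF=0$ and $\partial_xE_yF=E_y\partial_xF$ for $y$ far from $x$. For a neighbor $y$ of $x$,
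\[
\partial_xE_yF=E_y\partial_xF+\Cov_y\big(F,V'(h(y)-h(x))\big).
\]
Differentiating the equation for $U^\Lambda$ gives, when $x+A\subset\Lambda$,
\[
\Big(1+\lambda+\sum_{y\in\Lambda\setminus\{x\}}(1-E_y)\Big)\partial_xU^\Lambda=\lambda j(x)+\sum_{y\in x+B}\Cov_y\big(U^\Lambda,V'(h(y)-h(x))\big).
\]
Invert the operator on the left and let $\Lambda\uparrow\Z^d$. The inverses converge strongly in $L^2$ by monotone convergence of forms, and hence in $L^1$. Also $U^\Lambda\to\lambda(\lambda-L)^{-1}X_j$ in $L^2$. By Lemma~\ref{inter} and the closedness of $\partial_0$, the form $u=\lambda(\lambda+\Delta)^{-1}j\eta$ satisfies
\[
\partial_0u(x)=(1+\lambda+K')^{-1}\Big(\lambda j(x)+\sum_{a\in B}\Gamma_au(x+a)\Big).
\]

Now $\hat u(k)=\hat j(k)u_k$, where $u_k=\lambda(\lambda+\Delta_k)^{-1}\eta$ is smooth in $k$. So $u(x)$ is summable, and we may take Fourier transforms. This gives
\[
\partial_0u_k=(1+\lambda+K')^{-1}\Big(\lambda+\sum_{a\in B}e^{ik\cdot a}\Gamma_au_k\Big)
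\]
when $\hat j(k)\ne0$, and then for all $k$ by continuity. Take $\lambda=\ep^2$ and $k=\ep\xi$. By Lemma~\ref{bloch}, $u_k\to v(\xi)$ as $\ep\to0$, and the claim follows.
\end{proof}

For neighbors $x$ and $y$, let $f_x$ be the conditional density of $h(x)$, and set
\[
q_{x,y}(h)=\frac{\Cov_x\big(\one_{\{h(x)>s\}},V'(h(x)-h(y))\big)}{f_x(s)}\bigg|_{s=h(x)}.
\]
The function $V'$ is nondecreasing and not constant, and $f_x>0$. Hence $q_{x,y}>0$. Since $\sum_yV'(s-h(y))=-f_x'(s)/f_x(s)$, we also have $\sum_{y\in x+B}q_{x,y}=1$. Hoeffding's covariance formula gives $\Gamma_av=E_a[q_{a,0}\,\tau_a\partial_0v]$. So Lemma~\ref{deriv} says that $\partial_0v$ is a fixed point of
\[
\sT w=(1+K')^{-1}\sum_{a\in B}E_a[q_{a,0}\,\tau_aw].
\]
The operator $\sT$ is positive on $L^1(\nu)$. It preserves integrals, because
\[
\sum_{a\in B}\E[q_{a,0}\,\tau_aw]=\sum_{a\in B}\E[q_{0,-a}\,w]=\E w.
\]
If $w$ is a real fixed point, then $|w|\le\sT|w|$, with equal integrals. So $w^+$ and $w^-$ are fixed points as well.

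\vs
We need one elementary fact, here and in Section~\ref{intsec}. If $K$ is nonnegative and self-adjoint with positivity preserving resolvents, $\lambda>0$ and $f\ge0$, then
\begin{equation}\label{support}
\{f>0\}\subset\{(\lambda+K)^{-1}f>0\}\quad\text{up to a null set}.
\end{equation}
Otherwise there would be a set $S$ of positive measure with $\la\one_S,(\lambda+K)^{-1}\one_S\ra=0$, which is impossible.

\vs
Let $w\ge0$ be a fixed point. By \eqref{support} and the positivity of $q_{a,0}$, for every $a\in B$,
\[
\{\tau_aw>0\}\subset\{E_a[q_{a,0}\,\tau_aw]>0\}\subset\{w>0\}.
\]
The outer sets have the same probability, so $\{w>0\}$ is translation invariant. By ergodicity, $w=0$ or $w>0$ almost surely. Thus every real fixed point has a sign, and one with integral zero vanishes. The fixed points therefore form a space of dimension at most one. Since $\partial_0$ is injective, the same is true of the span of the $v(\xi)$, and Theorem~\ref{general} gives (ii). \qed

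\subsection{The diffusion matrix}
Part (iii) rests on a variance bound, in which $\mathcal F_\Lambda$ is generated by the heights outside $\Lambda$.

\begin{lemma}\label{BL}
Under the assumptions of (iii) there is a constant $C$ with the following property. If $X=\sum_e g_e\,(h(y)-h(x))$ is a sum over edges $e=(x,y)$ inside a finite set $\Lambda$, then $\E\Var(X\mid\mathcal F_\Lambda)\le C\sum_eg_e^2$.
\end{lemma}

Assume the lemma. For $\phi\in C_c^\infty(\R^d)$, let $g$ be the discrete gradient of $\ep^{d/2-1}\phi(\ep\,\cdot)$. Then $X=X_j$, where $j$ is minus the discrete Laplacian of this function, and $\sum_eg_e^2\to\|D\phi\|_2^2$. The semigroup $P_t^\Lambda$ fixes $\E[X\mid\mathcal F_\Lambda]$, so
\[
\la X,(1-P_t^\Lambda)X\ra\le\E\Var(X\mid\mathcal F_\Lambda)\le C\sum_eg_e^2
\]
for all $t$. Let $\Lambda\uparrow\Z^d$, replace $t$ by $t/\ep^2$, and use \eqref{var} and \eqref{twoscale}. Letting $\ep\to0$ and then $t\to\infty$, we obtain
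\[
\int|\xi|^4|\hat\phi(\xi)|^2\frac{\mu}{\xi\cdot\Theta\xi}\,d\xi\le C\int|\xi|^2|\hat\phi(\xi)|^2\,d\xi.
\]
Since $\phi$ is arbitrary, $\xi\cdot\Theta\xi\ge\mu|\xi|^2/C$. This proves (iii). \qed

\begin{proof}[Proof of Lemma~\ref{BL}]
We may assume that $\gamma\le1$. For $e=(x,y)$ put
\[
\gamma_e=\gamma(h(y)-h(x)),\qquad m_e=E_x\gamma_e,\qquad\kappa_e=\frac{24(1+\Var_xh(x))}{m_e}.
\]
We first check that $\E\kappa_e<\infty$. Let $M$ be one plus the oscillation of $h$ on $x+B$. The density $f_x$ has its mode in the range of these heights, and it decays at a fixed exponential rate beyond distance one from that range. So $E_x(h(x)-h(y))^2\le CM^2$. Near the mode, $|f_x'/f_x|\le CM^\ell$, so $\sup f_x\le CM^\ell$. With conditional probability at least $1/2$ we thus have $cM^{-\ell}\le|h(x)-h(y)|\le CM$. Hence $\kappa_e$ is bounded by a polynomial in $M$, and is integrable.

For a smooth bounded $f$ we have $m_eE_xf=E_x[\gamma_ef]-\Cov_x(\gamma_e,f)$. We also have $\Var_x\gamma_e\le m_e$, and the Poincar\'e inequality $\Var_xf\le12\Var_xh(x)\,E_x(\partial_xf)^2$ for log-concave laws on the line \cite{Bo}. Together they give
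\begin{equation}\label{local}
(E_xf)^2\le\kappa_e\,E_x\big[\gamma_ef^2+(\partial_xf)^2\big].
\end{equation}

Now fix the heights outside $\Lambda$. Let $\E_\Lambda$ be the conditional expectation and $\mathcal L=\sum_{x\in\Lambda}(\partial_x^2-\partial_xH\,\partial_x)$. The set $\mathcal L(C_c^\infty(\R^\Lambda))$ is dense among the centered square integrable functions. Indeed, a function orthogonal to it is locally in $H^1$, because $H$ is locally Lipschitz, and is then constant by the Caccioppoli inequality; compare \cite{CFM}. Consequently
\[
\Var(X\mid\mathcal F_\Lambda)=\sup_{\psi\in C_c^\infty}\Big\{2\sum_eg_e\,\E_\Lambda f_e-\E_\Lambda(\mathcal L\psi)^2\Big\},\qquad f_e=\partial_y\psi-\partial_x\psi.
\]
Bochner's formula, applied to mollifications of $H$, and \eqref{poly} give
\[
\E_\Lambda(\mathcal L\psi)^2\ge\E_\Lambda\Big[\sum_{x,z}(\partial_x\partial_z\psi)^2+\sum_e\gamma_ef_e^2\Big]\ge\frac1{4d}\sum_e\E_\Lambda\big[\gamma_ef_e^2+(\partial_xf_e)^2\big].
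\]
By \eqref{local} and the Cauchy--Schwarz inequality, the supremum is at most $4d\sum_eg_e^2\,\E_\Lambda\kappa_e$. Taking expectations completes the proof.
\end{proof}

\section{Integer heights}\label{intsec}

In this section $R=1$, and the differences between neighboring heights lie in $\theta+\Z$, where $\theta\in\{0,\frac12\}$. The potential $V:\theta+\Z\to\R\cup\{\infty\}$ is symmetric and convex, with $e^{-V}$ summable. It is finite exactly on $[-m,m]$, where $m>0$ is either an element of $\theta+\Z$ or $\infty$. A surface is \emph{allowed} if all its edges have finite energy. We assume that $\nu$ is a gradient Gibbs measure for $V$ whose slope satisfies $|p_i|<m$ for all $i$.

\vs
The jumps are $0$ or $\pm1$, with probabilities $r^\pm(h)=\pi(h,\{\pm1\})$ such that, on allowed surfaces,
\begin{equation}\label{mono}
\begin{cases}
r^\pm(h)>0\text{ if and only if }h\pm\delta_0\text{ is allowed, and}\\
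r^+\text{ is nondecreasing and }r^-\text{ is nonincreasing in each }h(a),\ a\in B.
\end{cases}
\end{equation}
Since $V$ is convex, the Metropolis rule $r^\pm=\frac12\min(1,e^{H(h)-H(h\pm\delta_0)})$ is an example. The setting includes the solid-on-solid and discrete Gaussian models at all temperatures, and the uniform measures on integer Lipschitz functions and graph homomorphisms.

\subsection{Convex potentials}

\begin{theorem}\label{integer}
Assume \eqref{ass} and \eqref{mono}. Then $Z^\ep$ converges to \eqref{ew}.
\end{theorem}

The proof adds to $\Delta_0$ a nonnegative term that vanishes on the $v(\xi)$ and makes all off-diagonal entries nonpositive. It uses a connectivity lemma, which is proved at the end of the subsection.

\vs
An \emph{edge} is a pair $(h,x)$ such that $h$ and $h+\delta_x$ are allowed. The map $g\mapsto w=g(\cdot,1)$ identifies $\cH_0$ with $L^2(r^+\nu)$. We write $w_x=\tau_xw$ and $r_x^\pm=\tau_xr^\pm$, and think of $w_x(h)$ as the value of $w$ on the edge $(h,x)$. Then
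\begin{equation}\label{div}
\nabla_0^*w=r_0^-(h)\,w_0(h-\delta_0)-r_0^+(h)\,w_0(h).
\end{equation}
Consider the following links between edges.
\begin{enumerate}
\item[(a)] $(h,x)$ and $(h+\delta_y,x)$, for $y\ne x$.
\item[(b)] $(h,x)$ and $(h+\delta_x,x)$.
\item[(c)] $(h,x)$ and $(h+\delta_x,y)$, for a neighbor $y$ of $x$ such that $n=h(y)-h(x)$ satisfies $V(n-1)+V(n+1)>2V(n)$.
\end{enumerate}

\begin{lemma}\label{connect}
For $\nu$-almost every $h$, these links connect all the edges $(h',x)$ for which $h'$ differs from $h$ at finitely many sites.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{integer}]
Fix $a\in B$. In what follows $w_0$ and $w_a$ are evaluated at $h$, while $w_0'=w_0(h+\delta_a)$ and $w_a'=w_a(h+\delta_0)$. We call $h$ a \emph{square} if $h+\delta_0$ and $h+\delta_a$ are allowed, in which case so is $h+\delta_0+\delta_a$. Likewise, if each of two sites can be lowered, then both can. From \eqref{div} and detailed balance, for real $w$,
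\[
\la w,\sB_aw\ra=\E\big[c_3\,w_0w_a+c_4\,w_0'w_a'-c_1\,w_0w_a'-c_2\,w_aw_0'\big],
\]
where
\begin{gather*}
c_1=r_0^+(h)\,r_a^+(h+\delta_0),\qquad c_2=r_a^+(h)\,r_0^+(h+\delta_a),\qquad c_3=r_0^+(h)\,r_a^+(h),\\
c_4=c_1\,\frac{r_0^-(h+\delta_0+\delta_a)}{r_0^-(h+\delta_0)}=c_2\,\frac{r_a^-(h+\delta_0+\delta_a)}{r_a^-(h+\delta_a)}.
\end{gather*}
A coefficient is $0$ if its term involves a surface that is not allowed. Let $c=\min(c_1,c_2)$, which is positive exactly on squares. By \eqref{mono},
\begin{equation}\label{order}
c_3,c_4\le c\le c_1,c_2.
\end{equation}
Define a bounded nonnegative operator $\mathsf C$ on $\cH_0$ by
\[
\la w,\mathsf Cw\ra=\frac12\sum_{a\in B}\E\big[c\,(w_0+w_a'-w_a-w_0')^2\big].
\]
In $\la w,(\Delta_0+\mathsf C)w\ra$, the off-diagonal terms that belong to $a\in B$ are
\begin{equation}\label{offdiag}
\E\big[(c_3-c)w_0w_a+(c_4-c)w_0'w_a'+(c-c_1)w_0w_a'+(c-c_2)w_aw_0'-c(w_0w_0'+w_aw_a')\big].
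\end{equation}
The off-diagonal term of $\la w,\sB_0w\ra$ is $-2\E[r_0^+r_0^-\,w_0(h)w_0(h-\delta_0)]$. By \eqref{order}, all these coefficients are nonpositive. Hence
\[
\Delta_0+\mathsf C=K_0+\sM-\sT\ge0,
\]
where $\sM$ is a bounded multiplication operator and $\sT$ is bounded, self-adjoint and positivity preserving. The form of $K_0$ is a Dirichlet form. So the form of $\Delta_0+\mathsf C$ does not increase when $w$ is replaced by $|w|$. It follows that, if $w$ is real and lies in the kernel of $\Delta_0+\mathsf C$, then so do $w^+$ and $w^-$.

Let $w\ge0$ be in this kernel. For $y$ far from $0$, write $K_0=K^y+1-\Pi_y$. With $\lambda>\|\sM\|$,
\[
w=(\lambda+1+K^y)^{-1}\big((\lambda-\sM)w+\sT w+\Pi_yw\big).
\]
By \eqref{support}, $\{w>0\}$ contains $\{\sT w>0\}$ and $\{\Pi_yw>0\}$. Therefore, if two edges are coupled by a strictly negative coefficient or by a move at a far site, then $w$ is almost surely positive on both or on neither.

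This covers links (a) and (b). Consider a link (c), with $x=0$ and $y=a$. If $h$ is not a square, its coefficient is $-c_1<0$. If $h$ is a square, the numbers $c_1,\dots,c_4$ are not all equal. Otherwise the rates at $a$ along the square would not depend on $h(0)$, and detailed balance would give $V(n-1)+V(n+1)=2V(n)$. So one of the first four coefficients in \eqref{offdiag} is negative. Together with the links (a), it connects all four edges of the square.

The Gibbs property shows that null sets are preserved by allowed modifications of finitely many heights. By Lemma~\ref{connect}, for almost every $h$, the function $w$ is positive either on all the edges of that lemma or on none. This dichotomy is translation invariant. By ergodicity, $w=0$ or $w>0$ almost everywhere. Thus every real element of the kernel of $\Delta_0+\mathsf C$ has a sign, and the kernel has dimension at most one.

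It remains to show that the $v(\xi)$ lie in this kernel. They lie in $\cN$ by definition. For $j=\delta_0-\delta_{e_1}$, the form $\lambda(\lambda+\Delta)^{-1}j\eta$ is a gradient by Lemma~\ref{inter}, so it sums to zero around every square. Taking Fourier transforms, we find that $w=\lambda(\lambda+\Delta_k)^{-1}\eta$ satisfies
\[
w_0+e^{ik\cdot a}w_a'=e^{ik\cdot a}w_a+w_0'\quad\text{on squares},
\]
first when $\hat j(k)\neq0$ and then, by continuity, for all $k$. With $\lambda=\ep^2$ and $k=\ep\xi$, Lemma~\ref{bloch} gives $\mathsf Cv(\xi)=0$. Theorem~\ref{general} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{connect}]
Fix a representative of $h$. By a modification we mean an allowed surface that differs from $h$ at finitely many sites, and there by integers.

First, every allowed pattern $f$ on a finite box, with $f-h$ integer valued, occurs in a modification. This is clear if $m=\infty$. Otherwise, $h(z)=p\cdot z+o(|z|)$ by the ergodic theorem, and we take $\max(f^-,\min(h,f^+))$, where
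\[
f^+(z)=\min_y\big(f(y)+m|z-y|_1\big),\qquad f^-(z)=\max_y\big(f(y)-m|z-y|_1\big).
\]
Since $|p_i|<m$, this surface equals $h$ outside a finite set.

Next, links (a) connect any two edges $(h',x)$ and $(h'',x)$ with $h'(x)=h''(x)$. Replacing $h''$ by $\min(h',h'')$, we may assume that $h'\ge h''$. Among the sites where $h'>h''$, choose $y$ at which $h'$ is largest. Then $h'-\delta_y$ is allowed. To see this, let $z$ be a neighbor of $y$. If $h'(z)>h''(z)$, then $h'(z)-h'(y)+1\le1-\theta\le m$. Otherwise $h'(z)-h'(y)+1\le h''(z)-h''(y)\le m$. Moreover $x$ can still be raised, since the new value at $y$ lies between $h''(y)$ and $h'(y)$. Repeating this step leads from $h'$ to $h''$.

The class of an edge $(h',x)$ thus depends only on the pair $[x,h'(x)]$. If $m\ge1$, the pattern $s+(1-\theta)|z-x|_1$ allows $x$ to be raised twice, so (b) connects $[x,s]$ and $[x,s+1]$.

Finally, choose $n>0$ or $n=0$ such that $V(n-1)$ and $V(n)$ are finite and $V(n-1)+V(n+1)>2V(n)$. If $m<\infty$ we take $n=m$, and otherwise such an $n$ exists because $V$ is not affine. Let $y$ be a neighbor of $x$. Consider the pattern with heights $s$ at $x$ and $s+n$ at $y$, which increases by $1-\theta$ at each step away from $\{x,y\}$. It allows $x$ and then $y$ to be raised. So (c) connects $[x,s]$ and $[y,s+n]$. If $m=\frac12$, using this twice connects $[x,s]$ and $[x,s+1]$. In all cases, all the pairs are connected.
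\end{proof}

\subsection{Square ice}
Let $d=2$ and $\theta=m=\frac12$. Neighboring heights differ by $\pm\frac12$, and all allowed surfaces have the same weight. Each local minimum is raised, and each local maximum is lowered, at rate $\frac12$. For $p\in(-\frac12,\frac12)^2$ we let $\nu$ be the ergodic Gibbs measure of slope $p$. It is a local limit of uniform measures on tori with prescribed height change \cite[Chapters 8 and 9]{Sh}.

\begin{theorem}\label{ice}
For every $p\in(-\frac12,\frac12)^2$, the growth $Z^\ep$ converges to \eqref{ew} with $\mu>0$. For $p=0$, the matrix $\Theta$ is positive definite.
\end{theorem}

\begin{proof}
The convergence is a case of Theorem~\ref{integer}. To prove that $\mu>0$ we apply Lemma~\ref{flow} to a form obtained by routing the tower moves of \cite{LRS} through single flips.

For $a\in B$, call $y$ an \emph{$a$-ridge} site if $y+a$ is its only higher neighbor, and an \emph{$a$-valley} site if $y-a$ is its only lower neighbor. If $y$ is an $a$-ridge site, then $y+a$ is an $a$-ridge site or a local maximum, since its two neighbors off the line $y+\Z a$ are adjacent to sites lower than $y$. Similarly, if $y$ is an $a$-valley site, then $y-a$ is an $a$-valley site or a local minimum. Let $N_a(x;h)-1$ be the number of consecutive $a$-ridge sites $x-a,x-2a,\dots$, and let $M_a(x;h)-1$ be the number of consecutive $a$-valley sites $x+a,x+2a,\dots$.

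These numbers have exponential tails. Indeed, a run of such sites is a straight segment along which $h$ increases at every step, and
\[
\nu\big(h(na)-h(0)=n/2\big)\le e^{-cn}.
\]
To see this, argue as in \cite{CEP}. On the torus, reveal the heights along the segment one at a time. By monotonicity, the two possible values of the next height give conditional expectations of $h(na)-h(0)$ that differ by at most $1$. Now use Azuma's inequality and $|p\cdot a|<\frac12$, and pass to the limit.

On the edge $(h,0)$ define
\[
\beta(h)=\sum_{a\in B}N_a(0;h+\delta_0)\,M_a(0;h)-2.
\]
Then $\beta\in\cH_0$. Also $\beta\ge2$, and local minima have positive probability by the first step in the proof of Lemma~\ref{connect}. Hence $\la\beta,\eta\ra>0$.

Write $F\simeq F'$ if $F-F'=\sum_{i=1}^2(\tau_{e_i}S_i-S_i)$ with $S_i\in L^2(\nu)$. We claim that $G=\nabla_0^*\beta\simeq0$. Let $\one_{\max}(x)$ and $\one_{\min}(x)$ indicate local extrema, and put
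\[
U_a(x)=\one_{\min}(x)N_a(x;h+\delta_x)M_a(x;h),\qquad W_a(x)=\one_{\max}(x)N_a(x;h)M_a(x;h-\delta_x).
\]
By \eqref{div},
\[
2G=\sum_{a\in B}\big(W_a(0)-U_a(0)\big)-2\big(\one_{\max}(0)-\one_{\min}(0)\big).
\]
Let $N=N_a(0;h)$ and $M=M_a(a;h)$. If $0$ is a local maximum and $a$ is a local minimum, then $W_a(0)=N(M+1)$ and $U_a(a)=(N+1)M$. If only the first holds, then $W_a(0)=N$ and $U_a(a)=0$. If only the second holds, then $W_a(0)=0$ and $U_a(a)=M$. In every case,
\[
W_a(0)-U_a(a)=\one_{\max}(0)N-\one_{\min}(a)M.
\]
Let $n_a(y)$ be the number of consecutive $a$-ridge sites $y,y-a,\dots$. Then
\[
\one_{\max}(0)N=\one_{\max}(0)+\one_{a\text{-ridge}}(0)+n_a(-a)-n_a(0),
\]
and there is a symmetric identity for valleys. Summing over the four values of $a$, we obtain
\[
2G\simeq2\big(\one_{\max}(0)-\one_{\min}(0)\big)+\sum_{a\in B}\big(\one_{a\text{-ridge}}(0)-\one_{a\text{-valley}}(0)\big).
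\]
The right side is the number of lower neighbors of $0$ minus two. It equals $\sum_a(h(0)-h(a))\simeq0$, which proves the claim.

Since $d=2$, the normalizing factor in $j_n$ is of order $n^{-1}$. Summation by parts turns $\sum_xj_n(x)\tau_xG$ into a bounded multiple of
\[
n^{-2}\sum_{x,i}\phi_{x_i}(x/n)\,\tau_xS_i,
\]
up to an error that vanishes in $L^2(\nu)$. By the ergodic theorem, this tends in $L^2(\nu)$ to $\sum_i\E S_i\int\phi_{x_i}=0$. Lemma~\ref{flow} gives $\mu>0$.

Now let $p=0$. Duminil-Copin, Harel, Laslier, Raoufi and Ray \cite{DHLRR} proved that $\E(h(x)-h(0))^2\le C\log|x|$ for $|x|\ge2$, uniformly on tori with zero height change, and hence under $\nu$. Put $\varphi(k)=\int_0^\infty\la\eta,e^{-s\Delta_k}\eta\ra\,ds$. By \eqref{var} with $j=\delta_x-\delta_0$,
\[
\E(h(x)-h(0))^2\ge\int_{[-\pi,\pi]^2}|e^{ik\cdot x}-1|^2\varphi(k)\,\frac{dk}{(2\pi)^2}.
\]
Averaging over $x\in[-n,n]^2$ gives $\int_{1/n\le|k|\le1}\varphi(k)\,dk\le C\log n$. For every unit vector $\zeta$, Lemma~\ref{bloch} and Fatou's lemma give
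\[
\liminf_{\ep\to0}\ep^2\varphi(\ep\zeta)\ge\frac{\mu}{\zeta\cdot\Theta\zeta}.
\]
A second application of Fatou's lemma, in polar coordinates, shows that $\mu/(\zeta\cdot\Theta\zeta)$ is integrable over the unit circle. Since $\mu>0$, the matrix $\Theta$ has no null vector.
\end{proof}

\begin{thebibliography}{DHLRR}

\bibitem[AT]{AT} A. Aggarwal and F. Toninelli, \emph{Mixing times for Glauber dynamics of lozenge tilings of the hexagon}, arXiv:2605.26664.

\bibitem[AnT]{AnT} S. Andres and P. A. Taylor, \emph{Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model}, J. Stat. Phys. \textbf{182} (2021).

\bibitem[AW]{AW} S. Armstrong and W. Wu, \emph{The scaling limit of the continuous solid-on-solid model}, preprint, 2023.

\bibitem[BaS]{BaS} K. Bannai and M. Sasada, \emph{Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice}, arXiv:2111.08934.

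\bibitem[BiS]{BiS} M. Sh. Birman and T. A. Suslina, \emph{Second order periodic differential operators. Threshold properties and homogenization}, St. Petersburg Math. J. \textbf{15} (2004).

\bibitem[BSp]{BSp} M. Biskup and H. Spohn, \emph{Scaling limit for a class of gradient fields with nonconvex potentials}, Ann. Probab. \textbf{39} (2011).

\bibitem[Bo]{Bo} S. G. Bobkov, \emph{Isoperimetric and analytic inequalities for log-concave probability measures}, Ann. Probab. \textbf{27} (1999).

\bibitem[BCDP]{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. \textbf{232} (2006).

\bibitem[CMST]{CMST} P. Caputo, F. Martinelli, F. Simenhaus and F. L. Toninelli, \emph{``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion}, Comm. Pure Appl. Math. \textbf{64} (2011).

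\bibitem[C]{C} S. Chatterjee, \emph{Universality of deterministic KPZ}, arXiv:2102.13131.

\bibitem[CS]{CS} S. Chatterjee and P. E. Souganidis, \emph{Convergence of deterministic growth models}, Arch. Ration. Mech. Anal. \textbf{245} (2022).

\bibitem[CEP]{CEP} H. Cohn, N. Elkies and J. Propp, \emph{Local statistics for random domino tilings of the Aztec diamond}, Duke Math. J. \textbf{85} (1996).

\bibitem[CV]{CV} C. Conca and M. Vanninathan, \emph{Homogenization of periodic structures via Bloch decomposition}, SIAM J. Appl. Math. \textbf{57} (1997).

\bibitem[CFM]{CFM} D. Cordero-Erausquin, M. Fradelizi and B. Maurey, \emph{The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems}, J. Funct. Anal. \textbf{214} (2004).

\bibitem[CT]{CT} M. G. Crandall and L. Tartar, \emph{Some relations between nonexpansive and order preserving mappings}, Proc. Amer. Math. Soc. \textbf{78} (1980).

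\bibitem[D]{D} P. Dario, \emph{Hydrodynamic limit for a class of degenerate convex $\nabla\varphi$-interface models}, arXiv:2409.20405.

\bibitem[DHLRR]{DHLRR} H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi and G. Ray, \emph{Logarithmic variance for the height function of square-ice}, Comm. Math. Phys. \textbf{396} (2022).

\bibitem[DKLM]{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, preprint, 2026.

\bibitem[EW]{EW} S. F. Edwards and D. R. Wilkinson, \emph{The surface statistics of a granular aggregate}, Proc. Roy. Soc. London A \textbf{381} (1982).

\bibitem[FS]{FS} T. Funaki and H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. \textbf{185} (1997).

\bibitem[GOS]{GOS} G. Giacomin, S. Olla and H. Spohn, \emph{Equilibrium fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. \textbf{29} (2001).

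\bibitem[HS]{HS} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. \textbf{74} (1994).

\bibitem[JS]{JS} J. Jacod and A. N. Shiryaev, \emph{Limit theorems for stochastic processes}, second ed., Springer, 2003.

\bibitem[KPZ]{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, \emph{Dynamic scaling of growing interfaces}, Phys. Rev. Lett. \textbf{56} (1986).

\bibitem[KV]{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986).

\bibitem[LT]{LT} B. Laslier and F. L. Toninelli, \emph{Lozenge tiling dynamics and convergence to the hydrodynamic equation}, Comm. Math. Phys. \textbf{358} (2018).

\bibitem[Li]{Li} T. M. Liggett, \emph{Interacting particle systems}, Springer, 1985.

\bibitem[Lu]{Lu} S. Lu, \emph{Equilibrium fluctuations of a one-dimensional nongradient Ginzburg--Landau model}, Ann. Probab. \textbf{22} (1994).

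\bibitem[LRS]{LRS} M. Luby, D. Randall and A. Sinclair, \emph{Markov chain algorithms for planar lattice structures}, SIAM J. Comput. \textbf{31} (2001).

\bibitem[NS]{NS} A. Naddaf and T. Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. \textbf{183} (1997).

\bibitem[Sh]{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\bibitem[Sp]{Sp} H. Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Stat. Phys. \textbf{71} (1993).

\bibitem[T]{T} F. L. Toninelli, \emph{$(2+1)$-dimensional interface dynamics: mixing time, hydrodynamic limit and anisotropic KPZ growth}, arXiv:1711.05571.

\bibitem[Va]{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in Asymptotic problems in probability theory, Pitman Res. Notes Math. Ser. \textbf{283}, 1993.

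\end{thebibliography}

\end{document}
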